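\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\let\geq\geqslant
\let\leq\leqslant
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WT}{\mathrm{(WT)}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Definable bi-Lipschitz triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact sets definable in an o-minimal structure on the real field are definably bi-Lipschitz homeomorphic to a polyhedron. They are exactly the sets which are metrically conical at every point. They are also characterized by a topological condition: every weak tangent, with its Euclidean factor removed, is definably homeomorphic to a cone. As applications we obtain a criterion for the metric conicalness of isolated singularities in every dimension, and bi-Lipschitz PL structures on definable Lipschitz manifolds.
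\end{abstract}
\maketitle

\section*{Introduction}

By the work of Cairns and Whitehead \cite{Wh}, a compact smooth manifold is bi-Lipschitz homeomorphic to a polyhedron. Compact semialgebraic sets \cite{Lo}, and more generally compact sets definable in an o-minimal structure \cite{D1}, are homeomorphic to polyhedra, but a cusp shows that the homeomorphism cannot always be bi-Lipschitz. Two substitutes exist. The Lipschitz triangulations of Valette \cite{Va} describe the metric by giving the simplexes degenerate, non-Euclidean metrics. The triangulations of Czapla \cite{Cz} are Lipschitz, and their inverses satisfy a weak Lipschitz condition along the images of the simplexes.

This leaves the problem of deciding which definable sets have a triangulation that is bi-Lipschitz in the ordinary sense. Its local form asks when a singularity is \emph{metrically conical}, i.e.\ bi-Lipschitz homeomorphic to the cone over its link. For the inner metric the answer is known for real surfaces \cite{Bi} and for normal complex surfaces \cite{BNP}. In higher dimensions one knows obstructions, such as choking horns \cite{BFGO} and fast cycles \cite{KM}, and the authors of \cite{BFGO} expect that there are others. As far as we know, no necessary and sufficient condition was available there. Nor was it known whether conical structures at all points of a set can be assembled into a triangulation.

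In this article we solve the problem for definable homeomorphisms, in every dimension and in every o-minimal structure on $\R$ (Theorem \ref{trm: main}). For a compact definable set $X$ the following turn out to be equivalent: $X$ has a definable bi-Lipschitz triangulation; every germ of $X$ is definably bi-Lipschitz homeomorphic to a cone; every limit of magnifications of $X$, with moving centre, is the product of a Euclidean space and a set which has no further Euclidean factor and is definably homeomorphic to a cone. The last condition asks only for homeomorphisms, with no metric control. The theorem allows finitely many distinguished subsets, so it covers the ambient problem as well. It has a version for families and a version for germs, and the latter decides the definable metric conicalness of every isolated singularity.

The proof is an induction on dimension, carried out over a nonarchimedean field. We first cut a locally polyhedral set into pieces which are bi-Lipschitz cones over their boundaries (Proposition \ref{prop: local-global}). We then show that the geometry of a definable set changes only near finitely many points and at finitely many scales, and we pass through these scales one at a time (Theorem \ref{trm: Tm}).

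Several devices come from earlier work. Triangulating a set of lower dimension by induction and then extending conically is the method of \cite{Cz}. Our pieces are cells of power diagrams of balls centred on strata, as in mesh generation \cite{CDR}. The gluing of embeddings close to the identity follows the pattern of \cite{Si} and \cite{Su}, although definability allows an elementary proof. The finite set in Section \ref{sec: main} plays the part of the $0$-skeleton in the stratifications of \cite{Mo} and \cite{Ha}. Lebedeva \cite{Le} has recently obtained bi-Lipschitz conical charts on Alexandrov spaces by a related scheme with boundedly many changes of scale.

We fix an o-minimal structure on the field $\R$, and \emph{definable} refers to it. We use freely its basic properties \cite{D1}. Sets carry the distance induced from the ambient Euclidean space.

\section{Weak tangents}\label{sec: tangents}

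This section introduces the topological condition and shows that it is necessary.

\begin{definition}
A \emph{system} in $\R^N$ is a finite family $X=(X_0,\dots,X_l)$ of closed definable sets with $X_i\subset X_0$, called its \emph{members}. We also write $X$ for $X_0$; compactness and dimension refer to $X_0$. Operations on systems are performed member by member. An embedding or homeomorphism $f$ between subsets of systems $X$, $Y$ is always required to satisfy $x\in X_i\Leftrightarrow f(x)\in Y_i$. We write $X\sim Y$, or $(X,p)\sim(Y,q)$ for germs, if there is a definable bi-Lipschitz homeomorphism.
\end{definition}

A \emph{cone} is a nonempty system invariant under all dilations $x\mapsto tx$, $t>0$. A system is \emph{polyhedral} if its members are finite unions of closed convex polyhedra. For a compact polyhedral system $P$ we put
$$cP=\{(su,s):\ u\in P,\ s\geq0\}\cup\{0\}.$$
If $P_i=\emptyset$ and $i>0$, the corresponding member of $cP$ may be either $\emptyset$ or $\{0\}$. A \emph{bi-Lipschitz triangulation} of a compact system $X$ is a definable bi-Lipschitz homeomorphism from a polyhedral system onto $X$. We call $X$ \emph{locally polyhedral} if each of its germs is equivalent under $\sim$ to a germ of a polyhedral system.

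\begin{definition}
A \emph{weak tangent} of $X$ at $p\in X$ is a Kuratowski limit
$$Y=\lim_{\nu\to\infty}\frac{X-x_\nu}{r_\nu},\qquad x_\nu\in X,\quad x_\nu\to p,\quad r_\nu\to0^+.$$
\end{definition}

Every such sequence has a convergent subsequence, and the limit is definable (\cite{MS}, \cite{D2}). For $x_\nu=p$ we get the tangent cone $T_pX$. The set of weak tangents at $p$ is closed under limits and under the translations $Y\mapsto Y-y$, $y\in Y$.

Let $f:(X,p)\to(X',p')$ be a definable bi-Lipschitz homeomorphism. A subsequence of its rescalings converges to a bi-Lipschitz homeomorphism from $Y$ onto a weak tangent of $X'$ at $p'$. The limit is definable, because its graph is a weak tangent of the graph of $f$. In particular, if $(X,p)\sim(C,0)$ for a cone $C$, then $(X,p)\sim(T_pX,0)$.

\begin{definition}
Let $\Inv Y$ be the space of vectors $v$ such that $Y_i+tv=Y_i$ for all $i$ and all $t\in\R$. For a subspace $V\subset\Inv Y$ put $Y/V=Y\cap V^\perp$. The \emph{core} of $Y$ is $Y/\Inv Y$. It is \emph{conical} if it is definably homeomorphic to a cone. We say that $X$ satisfies \emph{the condition} $\WT$ at $p$ if all its weak tangents at $p$ have conical cores, and that it satisfies $\WT$ if this holds at every point.
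\end{definition}

Since $Y/V$ is the product of the core and a Euclidean space, the core is conical if and only if every $Y/V$ is definably homeomorphic to a cone. A translate of a cone has a conical core.

\begin{remark}
The cusp $y^2=x^3$ has a weak tangent whose core consists of two points. The horn $y^2+z^2=x^3$ has one whose core is a circle. Neither satisfies $\WT$.
\end{remark}

\begin{lemma}\label{lem: invariance}
If $(X,p)\sim(X',p')$ and $X'$ satisfies $\WT$ at $p'$, then $X$ satisfies $\WT$ at $p$.
\end{lemma}
\begin{proof}
Let $Y$ be a weak tangent at $p$, let $V=\Inv Y$, and let $F:Y\to Y'$ be a definable bi-Lipschitz homeomorphism onto a weak tangent at $p'$. Take $v\in V$. The definable mappings $y\mapsto F(y+tv)-F(tv)$ are uniformly bi-Lipschitz and are bounded in $t$ for each $y$. So they converge, as $t\to+\infty$, to a definable bi-Lipschitz homeomorphism $F'$ of $Y$ onto another weak tangent at $p'$.

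The derivative of $t\mapsto F(y+tv)$ has a limit $w$ at $+\infty$. It does not depend on $y$, because $F(y+tv)-F(tv)$ is bounded. Hence $F'(y+sv)=F'(y)+sw$. Such identities survive when the construction is repeated with another vector of $V$.

After running through a basis of $V$, we may assume that $F(y+v)=F(y)+\Lambda v$ for all $v\in V$, with $\Lambda$ linear and injective. Then $\Lambda V\subset\Inv Y'$, and $F$ induces a definable homeomorphism from $Y/V$ onto $Y'/\Lambda V$.
\end{proof}

\begin{proposition}\label{prop: necessity}
Let $U\subset X$ be open. Suppose that for each $p\in U$ there is a cone $C$ with $(X,p)\sim(C,0)$. Then $X$ satisfies $\WT$ at every point of $U$.
\end{proposition}
\begin{proof}
Suppose not. By Lemma \ref{lem: invariance}, one of these cones fails $\WT$ at $0$. Among all cones which model a germ at a point of $U$ and fail $\WT$ at $0$, choose $C$ with $V=\Inv C$ of largest dimension.

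Let $Y=\lim(C-x_\nu)/r_\nu$ have a core which is not conical. We may assume $x_\nu\in V^\perp$. As $Y$ is not a translate of $C$, we have $|x_\nu|/r_\nu\to\infty$. Passing to a subsequence, let $x_\nu/|x_\nu|\to q$. By homogeneity, $Y$ is a weak tangent of $C$ at $tq$ for every $t>0$.

For small $t$ the germ $(C,tq)$ is equivalent to a germ of $X$ at a point of $U$. So it is equivalent to the germ of a cone, and hence to $(T_qC,0)$. Thus $T_qC$ also models a germ at a point of $U$ and fails $\WT$ at $0$. But $\Inv T_qC\supset V\oplus\R q$, contrary to the choice of $C$.
\end{proof}

\section{Definable families of Lipschitz mappings}\label{sec: families}

Here we prove that a definable family of Lipschitz mappings has bounded variation, and we deduce a gluing theorem.

Let $\RR$ be a $(2^{\aleph_0})^+$-saturated elementary extension of our structure. Objects definable over $\R$ are called \emph{standard}, and $A^*$ is the extension of a standard set $A$. An element of $\RR$ is \emph{finite} if it is bounded by a real number; it then has a standard part $\st$. We write $x\approx y$ if $x-y$ is infinitesimal. For $a,b>0$ we write $a\lesssim b$ if $a/b$ is finite, $a\ll b$ if $a/b$ is infinitesimal, and $a\asymp b$ if $a\lesssim b\lesssim a$.

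Over $\RR$, all sets, systems and mappings are $\RR$-definable, and the words \emph{bounded} and \emph{Lipschitz}, as well as the sign $\sim$, refer to \emph{finite} constants. A definable function with finite values is bounded. For $A\subset\RR^N$, the set $\st A$ of standard parts of its finite points is closed and definable (\cite{MS}, \cite{D2}). There are at most $2^{\aleph_0}$ standard formulas. So if each point of an $\RR$-definable set satisfies one of a given list of them (with fixed parameters), finitely many already suffice. We refer to this as \emph{saturation}.

By transfer and saturation, the weak tangents of a standard system $X$ at $p$ are exactly the systems $\st((X^*-x)/r)$ with $x\in X^*$, $x\approx p$ and $0<r\ll1$. We say that a system $X$ over $\RR$ satisfies $\WT$ if $\st((X-x)/r)$ has a conical core for all finite $x\in X$ and all $0<r\ll1$.

\begin{lemma}\label{lem: variation}
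Let $A\subset\RR^n$ be bounded and let $I\subset[0,1]$ be an interval. Let $f_s:A\to\RR^N$, $s\in I$, be a bounded family of $L$-Lipschitz mappings, with $L$ finite. There are a finite set $E\subset I$ and a bounded, continuous, nondecreasing function $\lambda$ on $I$, of class $C^1$ outside $E$, such that
$$|f_s(x)-f_{s'}(x)|\leq\lambda(s')-\lambda(s)\qquad\text{if } s<s',\ [s,s']\cap E=\emptyset.$$
If each $s\mapsto f_s(x)$ is continuous, this holds for all $s<s'$.
\end{lemma}
\begin{proof}
Put
$$\omega(x,s)=\limsup_{s'\to s}\frac{|f_{s'}(x)-f_s(x)|}{|s'-s|},\qquad \omega(s)=\sup_x\omega(x,s).$$
Let $x(s)$ be any definable curve in $A$, and let $y(s)=f_s(x(s))$. We have
$$|f_{s'}(x(s))-f_s(x(s))|\leq L|x(s')-x(s)|+|y(s')-y(s)|.$$
Hence $\omega(x(s),s)\leq L|x'(s)|+|y'(s)|$ for all but finitely many $s$. The coordinates of $x$ and $y$ are bounded and piecewise monotone. Adding up their variations on the pieces, we get a bounded, continuous, nondecreasing definable function $\mu$ such that $\omega(x(s),s)\leq\mu'(s)$ for all but finitely many $s$.

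If $\omega=\infty$ on an interval of length $\ell$, we could choose $x(s)$ there with $\omega(x(s),s)\geq H$, where $H\ell$ is infinite. This contradicts the boundedness of $\mu$. So, outside a finite set, $\omega(s)<\infty$ and we can choose $x(s)$ with $\omega(x(s),s)\geq\omega(s)/2$. Take $\lambda=2\mu$ and apply the mean value inequality to $s\mapsto f_s(x)$.
\end{proof}

For a finite set $\Theta\subset(0,1]$ put $[\Theta]_K=\bigcup_{\theta\in\Theta}[\theta/K,K\theta]$.

\begin{corollary}\label{col: slow}
In Lemma \ref{lem: variation} let $I\subset(0,1]$. There is a finite set $\Theta\subset(0,1]$ such that for every real $\varepsilon>0$ there is a real $K$ with
$$|f_s(x)-f_{s'}(x)|\leq\varepsilon\,\frac{s'-s}{s}\qquad\text{if } s<s',\ [s,s']\subset I\setminus[\Theta]_K.$$
If the family is standard, we can take $\Theta\subset\R$.
\end{corollary}
\begin{proof}
Let $\Theta$ consist of $E$, the positive endpoints of $I$, and the positive endpoints of the intervals of monotonicity of $t\lambda'(t)$. Let $K=2^n$ and $t\in I\setminus[\Theta]_K$. If $t\lambda'(t)>\varepsilon$, the same inequality holds on $[t/K,t]$ or on $[t,Kt]$. Then $\lambda$ increases by at least $n\varepsilon/2$, which is impossible for a large standard $n$. For a standard family, $E$ and $\lambda$ can be chosen standard.
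\end{proof}

\begin{definition}
Let $X$ be a bounded system over $\RR$, let $Y=\st X$, and let $U\subset Y$ be open and definable. A \emph{lifting over} $U$ is a bi-Lipschitz embedding $g:U^*\to X$ such that $g(y)\approx y$ for all $y$, and whose image contains every point of $X$ with standard part in $U$.
\end{definition}

For a mapping with $g(y)\approx y$, the bi-Lipschitz inequalities need to be checked only for pairs $y\approx y'$.

\begin{lemma}\label{lem: deformation}
Let $Y$ be a compact standard system, let $g:U^*\to Y^*$ be a lifting, and let $K\subset U$ be compact and definable. There is a bi-Lipschitz homeomorphism $G$ of $Y^*$ such that $G(y)\approx y$ for all $y$, and $G=g$ on the extension of a neighbourhood of $K$.
\end{lemma}
\begin{proof}
Choose open definable sets with $K\subset U_2\Subset U_1\Subset U$. Choose a standard Lipschitz function $\chi:Y\to[0,1]$, equal to $1$ near $K$, with support in $U_2$.

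\textbf{Step 1.} We join $g$ to the identity. The restriction $g|_{U_1^*}$ is the member $g_a$, for some $a\in T^*$, of a standard family with a bounded parameter set $T$. We may assume that every member is an $L$-bi-Lipschitz embedding $U_1\to Y$ whose image contains $U_2$, with $L$ real. We may also assume that the function $\delta(b)=\sup|g_b-\id|$ is one of the coordinates of $b\in T$.

Partition $T$ into definable sets over which $(b,y)\mapsto g_b(y)$ is continuous (\cite{D1}, Chapter 6). Let $\tau$ be a triangulation of $\overline T$ compatible with these sets. Then $a=\tau(w)$, with $w$ in the extension of an open simplex. The points $w_s=\st w+s(w-\st w)$, $0<s\leq1$, lie in the same open simplex, and $w_s\approx w$. Hence $\delta(\tau(w_s))$ is infinitesimal and tends to $0$ with $s$.

So $g_0=\id$ and $g_s=g_{\tau(w_s)}$ define a path from $\id$ to $g$, with $g_s(y)\approx y$ and with $s\mapsto g_s(y)$ continuous. Reparametrize it by a normalization of $s+\lambda(s)$, where $\lambda$ comes from Lemma \ref{lem: variation}. Then $|g_s-g_{s'}|\leq\Lambda|s-s'|$ with $\Lambda$ finite.

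\textbf{Step 2.} We cut the path off. Every $g_s$ permutes the set $M=\{y\in Y^*:\st y\in U_2\}$. For a standard $n$, $0\leq j<n$ and $t\in[0,1]$ put
$$k_{j,t}=g_{j/n}^{-1}\circ g_{(j+t)/n}.$$
These mappings are $L^2$-bi-Lipschitz on $M$. Moreover $k_{j,0}=\id$ and $|k_{j,t}-k_{j,t'}|\leq L\Lambda|t-t'|/n$.

Define $G_j(y)=k_{j,\chi(y)}(y)$ on $(\supp\chi)^*$, and $G_j(y)=y$ elsewhere. Choose $n$ with $L\Lambda\operatorname{Lip}(\chi)/n\leq1/(2L^2)$. Then $G_j$ is bi-Lipschitz on $M$, and therefore on $Y^*$.

It is also onto. Indeed, for $y\in M$ the continuous definable mapping $t\mapsto\chi(k_{j,t}^{-1}(y))$ of $[0,1]$ has a fixed point $t$, and then $G_j(k_{j,t}^{-1}(y))=y$. Put $G=G_0\circ\dots\circ G_{n-1}$. Near $K$ this composition telescopes to $g_1=g$.
\end{proof}

\begin{definition}
A system $X$ over $\RR$ is \emph{polyhedral at} $(x,r)$, where $x\in X$ and $r>0$, if there are a bounded open definable subset $U$ of a standard polyhedral system and a bi-Lipschitz embedding $f:U^*\to(X-x)/r$ with the following two properties. First, $f(u)\approx0$ for some $u\in U$. Second, the image of $f$ contains the intersection of $(X-x)/r$ with a ball $B(0,\varepsilon)$ of real radius $\varepsilon>0$.
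\end{definition}

The property does not change if $(x,r)$ is replaced by $(x',r')$ with $r'\asymp r$ and $|x-x'|\ll r$.

\begin{remark}\label{rem: cones}
The extension of a polyhedral cone is polyhedral at every $(w,r)$. Indeed, after a dilation $w$ and $r$ are finite. In a triangulation of a bounded part of the cone take a closed simplex $\sigma$ of least dimension with $\dist(w,\sigma^*)\ll r$, and move $w$ onto $\sigma^*$. In a ball $B(w,\varepsilon r)$ the system is then a translate of its tangent cone along $\sigma$.
\end{remark}

\begin{proposition}\label{prop: gluing}
Let $X$ be a bounded system over $\RR$ which is polyhedral at $(x,1)$ for every $x\in X$. Then $Y=\st X$ is locally polyhedral and $Y^*\sim X$.
\end{proposition}
\begin{proof}
Let $p=\st x$, and let $f:U^*\to X$ be given by the definition, after translating back. The mapping $f_0=\st\circ f|_U$ is a standard bi-Lipschitz embedding into $Y$. Every point of $X$ at a small real distance from $x$ is $f(w)$ for some $w$ with $\st w\in U$. So the image of $f_0$ is a neighbourhood of $p$. Thus $Y$ is locally polyhedral, and $f\circ f_0^{-1}$ is a lifting over a neighbourhood of $p$.

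Let $g_1,g_2$ be liftings over neighbourhoods of compact definable sets $K_1,K_2$. Then $g_2^{-1}\circ g_1$ is a lifting into $Y^*$ over a neighbourhood of $K_1\cap K_2$. By Lemma \ref{lem: deformation} it agrees, over a smaller neighbourhood $W$, with a homeomorphism $G$ of $Y^*$.

Choose small open neighbourhoods $V_j$ of $K_j$ with $\overline V_1\cap\overline V_2\subset W$. The mappings $g_1$ on $V_1^*$ and $g_2\circ G$ on $V_2^*$ agree on the overlap. For any pair $y\approx y'$, one of the two formulas applies to both points. So together they form a lifting over $V_1\cup V_2$. After finitely many steps we have a lifting over $Y$, which is a bi-Lipschitz homeomorphism onto $X$.
\end{proof}

\section{A bi-Lipschitz triangulation of a locally polyhedral set}\label{sec: local-global}

The statement which we prove by induction is the following.

\medskip
\noindent$(T_m)$\quad\emph{If $X$ is a bounded system over $\RR$ which has dimension at most $m$ and satisfies $\WT$, then $X\sim P^*$ for a standard compact polyhedral system $P$.}
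\medskip

The statement $(T_{-1})$ concerns the empty set and is trivial. Taking standard parts, we see that $(T_m)$ gives a bi-Lipschitz triangulation of every compact standard system of dimension at most $m$ which satisfies $\WT$. In the rest of this section all objects are standard. Our aim is the next proposition.

\begin{proposition}\label{prop: local-global}
Assume $(T_{m-1})$. Then every compact, locally polyhedral system $X$ of dimension at most $m$ has a bi-Lipschitz triangulation.
\end{proposition}

By Proposition \ref{prop: necessity}, such an $X$ satisfies $\WT$. We need two lemmas about it.

\begin{lemma}\label{lem: radial}
There is a definable $C^1$ stratification of $X$, compatible with its members and satisfying the Whitney condition (a), with the following property. For each stratum $S$ there are a polyhedral cone $C$ and a constant $L$ such that, for every compact $K\subset S$ and every $\eta>0$, there are $r>0$ and definable $L$-bi-Lipschitz embeddings
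$$f_p:C\cap\overline B(0,r)\longrightarrow X,\qquad f_p(0)=p\in K,$$
whose images contain $X\cap B(p,r/L)$. Moreover, each curve $\gamma(t)=f_p(tu)$, where $u\in C$ and $|u|=1$, satisfies
\begin{equation}\label{eq: radial}
|t\gamma'(t)-(\gamma(t)-p)|\leq\eta\,|\gamma(t)-p|
\end{equation}
for all but finitely many $t\in(0,r]$.
\end{lemma}
\begin{proof}
Cover $X$ by finitely many polyhedral charts. Partition it into definable sets $\Sigma$, each contained in the image of one open simplex $\sigma$ under one chart $f$. Let $C$ be the tangent cone of the polyhedron along $\sigma$, and put $f_p(y)=f(f^{-1}(p)+y)$ for $p\in\Sigma$ and small $y\in C$. All the assertions about $f_p$ except \eqref{eq: radial} are clear.

Put $f_{p,s}(u)=(f_p(su)-p)/s$ for unit vectors $u\in C$. Let $\omega(p,r)$ be the least constant such that
$$|f_{p,s}(u)-f_{p,s'}(u)|\leq\omega(p,r)\,\frac{s'-s}{s}\qquad\text{for } 0<s<s'\leq r.$$
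By Corollary \ref{col: slow}, $\omega(p,r)\to0$ as $r\to0$. The left side of \eqref{eq: radial} is at most $\omega(p,r)\,t\leq L\omega(p,r)|\gamma(t)-p|$. So it suffices to make this convergence locally uniform on each stratum.

Let $S\subset\Sigma$ be a definable manifold. For each $n$, the positive definable function $p\mapsto\sup\{r:\omega(p,r)\leq1/n\}$ is continuous outside a nowhere dense subset of $S$. By Baire's theorem, the definable set of points of $S$ at which the convergence is not locally uniform has empty interior. So it has smaller dimension. The Whitney condition (a) also fails only on sets of smaller dimension \cite{Loi}. The usual downward induction on dimension gives the stratification.
\end{proof}

We fix this stratification.

\begin{lemma}\label{lem: cut}
Let $p$ lie in a stratum $S$. Let $g:\R^N\to\R^k$ be a definable $C^1$ mapping such that $g(p)=0$ and $g|_S$ is a submersion at $p$. Let $\Gamma$ be a polyhedral cone in $\R^k$. Then the system with members $X_i\cap g^{-1}(\Gamma_j)$ satisfies $\WT$ at $p$.
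\end{lemma}
\begin{proof}
Members $X_i$ not containing $p$ can be ignored. Choose $V\subset T_pS$ on which $\ell=d_pg$ is an isomorphism onto $\R^k$.

If $y$ is a point of $X_i$ nearest to $x$, then $x-y$ is orthogonal to the stratum through $y$. Let $\varepsilon>0$. By the condition (a), for $x$ near $p$ we get $|\langle x-y,v\rangle|\leq\varepsilon|x-y||v|$ for all $v\in V$. Integrating along a segment, we obtain
\begin{equation}\label{eq: translation}
\dist(x+v,X_i)\leq\dist(x,X_i)+\varepsilon|v|
\end{equation}
for $x$ near $p$ and small $v\in V$. In particular, $V\subset\Inv Y$ for every weak tangent $Y$ of $X$ at $p$.

Let $x\in X_i$ be near $p$ and let $\tau\in\R^k$ be small. Take $v\in V$ with $\ell v=\tau-g(x)$, and replace $x$ by a point of $X_i$ nearest to $x+v$. By \eqref{eq: translation}, this at least halves $|g(x)-\tau|$. Iterating, we find
\begin{equation}\label{eq: solve}
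y\in X_i\quad\text{with}\quad g(y)=\tau,\quad|y-x|\leq A\,|g(x)-\tau|,
\end{equation}
where $A$ is a constant.

Consider a weak tangent of the new system along $(x_\nu,r_\nu)$. We may assume that $(X-x_\nu)/r_\nu\to Y$ and $(\Gamma-g(x_\nu))/r_\nu\to\Gamma'$. The members of the weak tangent are then $Y_i\cap\ell^{-1}(\Gamma'_j)$. One inclusion is obvious, and the other follows from \eqref{eq: solve}.

This system is linearly isomorphic to the system of products $(Y/V)_i\times\Gamma'_j$. A vector leaves all these products invariant if and only if its two components lie in $\Inv(Y/V)$ and in $\Inv\Gamma'$. So the core is linearly isomorphic to the product of the cores of $Y$ and $\Gamma'$. Both are conical by Proposition \ref{prop: necessity}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: local-global}]
Let $X^k$ be the union of the strata of dimension at most $k$.

\textbf{Step 1.} For $k=0,\dots,m$ we choose a finite set $N_k\subset X^k$ and radii $r_p>0$, $p\in N_k$. Put $\pi_p(x)=|x-p|^2-r_p^2$. Let $\Omega_k$ be the union of the balls $B(p,r_p)$ for $p\in N_0\cup\dots\cup N_k$, and let $G_k=(\pi_p)_p$ with the same range of $p$. In the target of $G_k$ consider the arrangement of hyperplanes
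$$\{t_p=0\},\qquad\{t_p=t_q\}\quad(p\neq q\text{ in the same }N_j).$$
We require that $X^k\subset\Omega_k$, and that the restriction of $G_k$ to every stratum be transverse to every intersection of these hyperplanes.

Assume this done up to $k-1$, with $\Omega_{-1}=\emptyset$, and call the points chosen so far \emph{old}. The compact set $K=X^k\setminus\Omega_{k-1}$ lies in the $k$-dimensional strata. If it is empty, let $N_k=\emptyset$.

At a point $x\in K$, the old functions $\pi_{p'}$ vanishing at $x$ have independent differentials on the stratum. So they all increase along some tangent direction. By compactness there is $c\in(0,1/2)$ such that, for all small $\delta>0$, every point of $K$ is within $\delta/2$ of the set
$$K_\delta=\{p\in K:\ \dist(p,\Omega_{k-1})\geq c\delta\}.$$
Apply Lemma \ref{lem: radial} to the parts of $K$ in the various strata, with $\eta=c/24$. Then take $\delta$ so small that also $3\delta<r/L$, and $9\delta\leq c\,r_{p'}$ for all old $p'$.

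Let $N_k$ be a maximal subset of $K_\delta$ with mutual distances at least $c\delta$. Every point of $K$ is within $\delta$ of $N_k$. Choose $r_p\in(2\delta,3\delta)$ with $|r_p^2-r_q^2|\leq(c\delta)^2/2$. Then $X^k\subset\Omega_k$. Changing the numbers $r_p^2$ translates the new components of $G_k$. So a generic choice gives the transversality: apply Sard's theorem on the intersections of the strata with the preimages of the old flats.

\textbf{Step 2.} For $p\in N_k$, call \emph{constraints} the functions
$$\pi_p,\qquad\pi_p-\pi_q\quad(q\in N_k\setminus\{p\}),\qquad-\pi_{p'}\quad(p'\text{ old}).$$
Let $D_p$ be the set of points of $X$ where all the constraints are $\leq0$. Let $\partial D_p\subset D_p$ be the part where at least one of them vanishes. The sets $D_p$ cover $X$: for $x\in\Omega_k\setminus\Omega_{k-1}$ take $p\in N_k$ minimizing $\pi_p(x)$. The definitions also give $D_p\cap D_q\subset\partial D_p\cap\partial D_q$ for any two distinct chosen points.

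Every constraint $g$ is negative at $p$. We claim that
\begin{equation}\label{eq: angle}
\langle\nabla g(x),x-p\rangle\geq\frac c{12}\,|\nabla g(x)|\,|x-p|>0\qquad\text{if } g(x)=0,\ |x-p|\leq3\delta.
\end{equation}
For $g=\pi_p$ this is clear. The function $g=\pi_p-\pi_q$ is affine with $|\nabla g|=2|p-q|$, and the left side equals $-g(p)\geq|p-q|^2/2$. For $g=-\pi_{p'}$ we have $|\nabla g(x)|=2r_{p'}$, and the left side equals
$$|p-p'|^2-r_{p'}^2-|x-p|^2\geq2r_{p'}c\delta-9\delta^2\geq r_{p'}c\delta.$$
In each case \eqref{eq: angle} follows.

Let $\varphi$ be the maximum of the functions $g\circ f_p$ over all constraints $g$. It is Lipschitz on $C\cap\overline B(0,r)$, negative at $0$, and positive on the sphere of radius $r$. By \eqref{eq: radial} and \eqref{eq: angle}, in a neighbourhood of each of its zeros $\varphi$ increases along rays at a rate bounded below by a positive constant.

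Hence $t\mapsto\varphi(tu)$ has exactly one zero $T(u)$ for each unit vector $u\in C$. The function $T$ is positive and locally Lipschitz on a compact set, so it is Lipschitz. Since $f_p^{-1}(D_p)=\{0\}\cup\{tu:0<t\leq T(u)\}$, the mapping
\begin{equation}\label{eq: cone}
(tx,t)\longmapsto f_p\bigl(t\,f_p^{-1}(x)\bigr),\qquad x\in\partial D_p,\quad0\leq t\leq1,
\end{equation}
is a bi-Lipschitz homeomorphism from the compact cone over $\partial D_p$ onto $D_p$. It respects the members. If $\partial D_p=\emptyset$, then $D_p=\{p\}$.

\textbf{Step 3.} Let $B=\bigcup_p\partial D_p$, with members $X_i\cap B$ and $X_i\cap\partial D_p$. By transversality, $\dim B\leq m-1$. Each member has the form $X_i\cap G_m^{-1}(\Delta)$, where $\Delta$ is a union of closed faces of the arrangement.

Let $x\in B$, and let $\Lambda$ be the intersection of the hyperplanes through $G_m(x)$. Near $G_m(x)$, each $\Delta$ agrees with a $\Lambda$-invariant polyhedral cone. So Lemma \ref{lem: cut} applies to the composition of $G_m$ with the projection onto $\Lambda^\perp$. Thus $B$ satisfies $\WT$, and $(T_{m-1})$ gives a bi-Lipschitz triangulation $b:P\to B$.

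\textbf{Step 4.} As in \cite{Cz}, we extend $b$ conically. Attach to $P$ the cone over each subpolyhedron $b^{-1}(\partial D_p)$, using a new vertex in a new coordinate direction. Map this cone onto $D_p$ by the cone of $b$ followed by \eqref{eq: cone}. We get a definable homeomorphism $H$ from a polyhedral system onto $X$, which is bi-Lipschitz on each of finitely many closed pieces.

Both spaces are locally polyhedral. So in each of them, nearby points are joined by definable arcs of length at most a constant times their distance. Such an arc splits into finitely many subarcs, each lying in one piece. Therefore $H$ and $H^{-1}$ are locally Lipschitz, and by compactness they are Lipschitz.
\end{proof}

\section{The triangulation theorem}\label{sec: main}

We now complete the induction. First we describe a system over $\RR$ on annuli around one of its points.

\begin{lemma}\label{lem: slices}
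Let $X$ be a system over $\RR$, let $z\in X$, and put $L_s=\{u:|u|=1,\ z+su\in X\}$. There is a finite set $\Theta\subset(0,1]$, containing $1$, with the following property. Let $s\in(0,1]$ satisfy $s\not\asymp\theta$ for all $\theta\in\Theta$. Let $u\in L_s$, $x=z+su$ and $0<r\ll s$. Then
$$\st\frac{X-x}{r}=Y'+\R e,\qquad\text{where}\quad Y'=\st\frac{L_s-u}{r/s}\subset e^\perp,\quad e=\st u.$$
If $X$ and $z$ are standard, we can take $\Theta\subset\R$.
\end{lemma}
\begin{proof}
Apply Corollary \ref{col: slow} to the functions $\min(1,\dist(\cdot,L_{s,i}))$ on the unit sphere, and add $1$ to $\Theta$. If $|s'-s|\lesssim r$, then each point of $L_{s,i}$ is at distance $\ll r/s$ from $L_{s',i}$, and conversely. The points of $X_i$ at distance $\lesssim r$ from $x$ are the points $z+s'u'$ with $|s'-s|\lesssim r$, $u'\in L_{s',i}$ and $|u'-u|\lesssim r/s$. The assertion follows from the identity
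$$\frac{z+s'u'-x}{r}=\frac{s'-s}{r}\,u'+\frac{u'-u}{r/s}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop: annuli}
Assume $(T_{m-1})$. Let $X$ be a system over $\RR$ of dimension at most $m$ which satisfies $\WT$. There are a real $K\geq2$, a standard integer $q$, and a definable family of sets $\Theta(z)\subset(0,1]$, indexed by $z\in X$ with $|z|\leq1$, such that $1\in\Theta(z)$, $\#\Theta(z)\leq q$, and the following holds. For every interval $J\subset(0,1]\setminus[\Theta(z)]_K$ there are a standard compact polyhedral system $P$ and a bi-Lipschitz homeomorphism
$$h:(cP)^*\cap\{s\in J\}\longrightarrow\{x\in X:|x-z|\in J\},\qquad|h(su,s)-z|=s.$$
\end{proposition}
\begin{proof}
Fix $z$ and take $\Theta$ from Lemma \ref{lem: slices}. Add to it the finitely many $s$ with $\dim L_s\geq m$. If $s\not\asymp\theta$ for all $\theta\in\Theta$, the lemma shows that $L_s$ satisfies $\WT$, because $Y'$ and $Y'+\R e$ have the same core. By $(T_{m-1})$, we have $L_s\sim P^*$ for some $P$.

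Call a \emph{scheme} a triple consisting of a standard compact polyhedral system, a standard family of mappings, and a real bi-Lipschitz bound. By saturation there is a real $K$ such that finitely many schemes serve all $s\in(0,1]\setminus[\Theta]_K$. By definable choice, this set splits into finitely many points and intervals, and on each interval we have uniformly bi-Lipschitz homeomorphisms $f_s:P^*\to L_s$ with $P$ fixed.

Apply Corollary \ref{col: slow} to these families with $\varepsilon=1$, and enlarge $\Theta$ and $K$. On every interval $J$ disjoint from $[\Theta]_K$ we then have one such family, and $|f_s-f_{s'}|\leq(s'-s)/s$ for $s<s'$. Put $h(su,s)=z+sf_s(u)$. For $s\leq s'$, the distance between $(su,s)$ and $(s'u',s')$ and the distance between their images are both $\asymp(s'-s)+s|u-u'|$. So $h$ is bi-Lipschitz.

Once $q$, $K$ and a finite list of schemes for the mappings $h$ are fixed, the existence of a suitable $\Theta$ is a first-order property of $z$. By saturation one such choice serves all $z$. Definable choice then gives the family $\Theta(z)$.
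\end{proof}

The topological hypothesis enters through the next lemma. We use the o-minimal Hauptvermutung: \emph{definably homeomorphic compact polyhedral systems are PL homeomorphic} (\cite{Sh}, Theorem 2.1).

\begin{lemma}\label{lem: PL}
Let $Q$ be a standard compact polyhedral system and $F\subset Q$ a subpolyhedron. Suppose that $(Q\times0)\cup(F\times[0,\infty))$ is definably homeomorphic to a cone. Then there are a compact polyhedral system $L$ and a definable bi-Lipschitz homeomorphism
$$Q'=(Q\times0)\cup(F\times[0,1])\longrightarrow cL\cap\{s\leq1\}$$
which takes $F\times1$ onto the base $\{s=1\}$.
\end{lemma}
\begin{proof}
Triangulating its link, we may assume that the cone is $cL$. Compactify both spaces by a point $\infty$, which we adjoin to every member and also take as a new member. We obtain a definable homeomorphism between the polyhedral systems $Q\cup(\infty*F)$ and $(0*L)\cup(\infty*L)$, where $*$ denotes the join. By the Hauptvermutung they are PL homeomorphic.

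The halves of $\infty*F$ and of $\infty*L$ adjacent to $\infty$ are derived neighbourhoods of $\infty$. Such neighbourhoods are unique up to a PL homeomorphism preserving the members (\cite{RS}, Theorem 3.8, whose proof preserves subcomplexes). Hence the closures of their complements are PL homeomorphic, with frontiers corresponding. These closures are equivalent under $\sim$ to $Q'$ and to $cL\cap\{s\leq1\}$.
\end{proof}

\begin{theorem}\label{trm: Tm}
The statement $(T_m)$ holds for every $m$.
\end{theorem}
\begin{proof}
Assume $(T_{m-1})$ and let $X$ be as in $(T_m)$. We may suppose that $X\subset\overline B(0,1/2)$. Take $K$, $q$ and $\Theta(z)$ from Proposition \ref{prop: annuli}.

\textbf{Step 1.} We find a finite set $Z\subset X$ such that $X$ is polyhedral at $(x,r)$ whenever $0<r\lesssim\dist(x,Z)$.

Call a pair $(y,z)$ of distinct points of $X$ \emph{good} if $|y-z|\notin[\Theta(z)]_{2K}$. Then Proposition \ref{prop: annuli} applies to the interval $[\,|y-z|/2,\,2|y-z|\,]$. Put
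$$\rho(x)=\sup\Bigl(\{0\}\cup\bigl\{\tfrac14|y-z|-|x-y|:\ (y,z)\text{ is good}\bigr\}\Bigr).$$
This function is definable and $1$-Lipschitz. By Remark \ref{rem: cones}, $X$ is polyhedral at $(x,r)$ for $0<r\lesssim\rho(x)$. Moreover, for $x,z\in X$,
\begin{equation}\label{eq: rho}
\rho(x)<\tfrac14|x-z|\quad\Longrightarrow\quad|x-z|\in[\Theta(z)]_{2K}.
\end{equation}

Let $F_0=X$. If $F_{j-1}\neq\emptyset$, choose $z_j$ minimizing $\rho$ on $F_{j-1}$, and put
$$F_j=\{x\in F_{j-1}\setminus\{z_j\}:\ \rho(x)\leq\tfrac15|x-z_j|\}.$$
By \eqref{eq: rho}, $z_j$ is not a limit point of $F_j$. So $F_j$ is closed and the construction can continue. For $j<l$ we have $\rho(z_j)\leq\rho(z_l)\leq|z_l-z_j|/5$. Hence, by \eqref{eq: rho}, the distances from any one of the points $z_j$ to all the others lie in $q$ intervals of ratio $4K^2$.

This bounds the number of points. Indeed, there is a standard $M$ such that any set of diameter $d$ is covered by $M$ sets of diameter at most $d/(10K^2)$. Given $2M^q$ of the points, we find subsets $Z_0\supset\dots\supset Z_q$ with at least two elements each and with $\diam Z_{k+1}\leq\diam Z_k/(10K^2)$. Fix $z\in Z_q$. Each $Z_k$ contains a point whose distance from $z$ is between $\frac12\diam Z_k$ and $\diam Z_k$. No two of these $q+1$ distances lie in one interval of ratio $4K^2$, a contradiction.

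So the construction stops with some $F_j=\emptyset$. The set $Z$ of chosen points satisfies $\rho(x)\geq\dist(x,Z)/5$, as required.

\textbf{Step 2.} Let $a_1\ll a_2\ll\dots\ll a_n=1$ represent the classes of $\bigcup_{z\in Z}\Theta(z)$ under $\asymp$. We prove by induction on $j$ that $X$ is polyhedral at $(x,a_j)$ for all $x\in X$.

If $\dist(x,Z)\gtrsim a_j$, this is Step 1. Otherwise it suffices to treat $x=z\in Z$. For a small real $\varepsilon>0$ put $\beta=\varepsilon a_j$, and put $\alpha=a_{j-1}/\varepsilon$ if $j>1$. Proposition \ref{prop: annuli} gives a homeomorphism $h$ over $J=[\alpha,\beta]$, or over $J=(0,\beta]$ if $j=1$. In the case $j=1$ we extend $h$ by $h(0)=z$, and we are done.

Let $j>1$. Translate and rescale so that $z=0$ and $\alpha=1$. Then $\beta$ is infinite, and by the inductive assumption $X$ is polyhedral at every $(x,1)$. The system $W=\st X$ has a conical core, because $\alpha$ was infinitesimal before the rescaling. So $W$ is definably homeomorphic to a cone.

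\textbf{Step 3.} Let $D=X\cap\overline B(0,2)$, with the additional member $\partial D=X\cap\{|x|=2\}$. This system is polyhedral at every $(x,1)$. For $|x|\approx2$ this is shown by $h$, and for the other points it is the inductive assumption. By Propositions \ref{prop: gluing} and \ref{prop: local-global}, there is a bi-Lipschitz homeomorphism
$$\phi:(Q,F)^*\longrightarrow(D,\partial D),$$
where $(Q,F)$ is a standard compact polyhedral system.

The standard parts of $\phi$ and $h$ show that $W$ is definably homeomorphic to $(Q\times0)\cup(F\times[0,\infty))$. So Lemma \ref{lem: PL} applies.

Write $\phi(y)=h(2\psi(y),2)$ for $y\in F^*$. Extend $\phi$ to $(Q')^*$ by
$$(y,t)\longmapsto h\bigl((2+t)\psi(y),\,2+t\bigr).$$
This is a homeomorphism onto $X\cap\overline B(0,3)$, bi-Lipschitz on each of the two pieces. Let $x$ be in the inner piece and $x'$ in the outer one, and let $x''$ be the projection of $x'$ to the interface along the product structure. Both in the source and in the target, $|x'-x''|$ is bounded by a finite multiple of the difference of levels, so $|x'-x''|\lesssim|x-x'|$. Thus $|x-x'|\asymp|x-x''|+|x''-x'|$ on both sides, and the homeomorphism is bi-Lipschitz.

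By Lemma \ref{lem: PL} we obtain a bi-Lipschitz homeomorphism from $(cL)^*\cap\{s\leq3\}$ onto $X\cap\overline B(0,3)$. On the base it has the form $(3u,3)\mapsto h(3\psi'(u),3)$, where $\psi':L^*\to P^*$ is bi-Lipschitz. Extend it by
$$(su,s)\longmapsto h(s\psi'(u),s),\qquad3\leq s\leq\beta.$$
By the same argument this is a bi-Lipschitz homeomorphism from $(cL)^*\cap\{s\leq\beta\}$ onto $X\cap\overline B(0,\beta)$. The vertex goes to a point of norm at most $3\ll\beta$. Dividing by $\beta$, we see that $X$ is polyhedral at $(z,\beta)$. In the original scale $\beta\asymp a_j$, so the induction on $j$ is complete.

\textbf{Step 4.} For $j=n$ we get that $X$ is polyhedral at every $(x,1)$. Propositions \ref{prop: gluing} and \ref{prop: local-global} now give $(T_m)$.
\end{proof}

\begin{theorem}[Definable bi-Lipschitz triangulation]\label{trm: main}
Let $X$ be a compact definable subset of $\R^N$, given together with finitely many closed definable subsets. The following conditions on this system are equivalent:
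\begin{itemize}
\item[a)] $X$ has a definable bi-Lipschitz triangulation;
\item[b)] every germ $(X,p)$ is definably bi-Lipschitz homeomorphic to the germ of a cone at its vertex;
\item[c)] the core of every weak tangent of $X$ is definably homeomorphic to a cone.
\end{itemize}
\end{theorem}
\begin{proof}
The implication a)$\Rightarrow$b) is obvious, and b)$\Rightarrow$c) is Proposition \ref{prop: necessity}. If c) holds, Theorem \ref{trm: Tm} gives a bi-Lipschitz homeomorphism $P^*\to X^*$. Its standard part is the required triangulation.
\end{proof}

\begin{remark}
In c) one cannot replace the cores by the weak tangents themselves. Let $M$ be Mazur's compact contractible PL $4$-manifold \cite{Ma}. Its boundary is not simply connected, and $M\times[0,1]$ is a PL ball. Realize $M$ as a polyhedron and put
$$C=c(\partial M),\qquad Y=(M\times1)\cup(C\cap\{s\geq1\}),$$
$$X=(0\times C)\cup\{(t,t^2y):t\neq0,\ y\in Y\}.$$
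Up to translation and dilation, the weak tangents of $X$ at $0$ are $\R\times Y$ and some polyhedral cones. All of them are definably homeomorphic to cones, since $\R\times Y$ is definably homeomorphic to $\R^5$. But a cone which is a $4$-manifold has a simply connected link, while $Y$ is not simply connected at infinity. So $Y$ is not homeomorphic to a cone, and $X$ fails $\WT$ at $0$.
\end{remark}

\begin{remark}
Theorem \ref{trm: main} also settles the problem for the inner metric. A connected compact definable set $X$ is definably bi-Lipschitz homeomorphic, for the inner metrics, to a set $\widetilde X$ on which the inner and outer metrics are equivalent (\cite{BM}; \cite{Sa}, Theorem 3.3). Connected compact polyhedra have the latter property. So $X$ has a definable triangulation which is bi-Lipschitz for the inner metrics if and only if $\widetilde X$ satisfies $\WT$.
\end{remark}

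\section{Germs, families and Lipschitz manifolds}\label{sec: applications}

We finish with some consequences. The first one is the local version of the theorem.

\begin{corollary}\label{col: germ}
A germ $(X,p)$ is definably bi-Lipschitz homeomorphic to the germ of a polyhedral cone at its vertex if and only if $X$ satisfies $\WT$ at $p$. In particular, an isolated singularity is definably bi-Lipschitz homeomorphic to the cone over its link if and only if it satisfies $\WT$.
\end{corollary}
\begin{proof}
Necessity follows from Lemma \ref{lem: invariance} and Proposition \ref{prop: necessity}. Conversely, for $0<b\ll1$ the system $(X^*-p)/b$ satisfies $\WT$. Apply Proposition \ref{prop: annuli} to it, with $z=0$ and $J=(0,\beta]$. By transfer we get a standard bi-Lipschitz homeomorphism $(cP,0)\to(X,p)$ which takes each level $s$ to the sphere of radius $s$. So the small links are bi-Lipschitz homeomorphic to $P$, and $(X,p)$ is equivalent to the cone over its link.

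If $X\setminus\{p\}$ is a $C^1$ manifold near $p$, the small links are compact $C^1$ manifolds. The cone over such a link satisfies the hypothesis of Proposition \ref{prop: necessity}. This gives necessity in the second statement.
\end{proof}

\begin{corollary}
Let $(X_t)_{t\in T}$ be a definable family of compact systems in a fixed ball. Suppose that every limit of systems $(X_{t_\nu}-x_\nu)/r_\nu$, where $x_\nu\in X_{t_\nu}$ and $r_\nu\to0^+$, has a conical core. Then there are a constant $L$ and finitely many polyhedral systems such that every $X_t$ is definably $L$-bi-Lipschitz homeomorphic to one of them.
\end{corollary}
\begin{proof}
For every $t\in T^*$ the system $X_t$ satisfies $\WT$, so Theorem \ref{trm: Tm} applies to it. By saturation, finitely many schemes serve all $t\in T^*$. The conclusion follows by transfer.
\end{proof}

Theorem \ref{trm: main} and the Hauptvermutung show that, under the condition $\WT$, the metric classification coincides with the topological one.

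\begin{corollary}
Two compact systems satisfying $\WT$ are definably bi-Lipschitz homeomorphic if and only if they are definably homeomorphic.
\end{corollary}

Our last result extends the theorem of Cairns and Whitehead.

\begin{corollary}
Let $X$ be a compact definable set, each point of which has a neighbourhood bi-Lipschitz homeomorphic to an open subset of $\R^n$. Assume that these charts are definable, or that $n\leq4$. Then $X$ is definably bi-Lipschitz homeomorphic to a PL manifold.
\end{corollary}
\begin{proof}
If the charts are definable, then b) of Theorem \ref{trm: main} holds. The resulting polyhedron is locally definably homeomorphic to $\R^n$, so it is a PL manifold \cite{Sh}.

Let $n\leq4$, and let $Y=\st((X^*-x)/r)$ be a weak tangent at $p$. Rescaling a chart shows that $Y$ is homeomorphic to $\R^n$. If $|x-p|\lesssim r$, then $Y$ is a translate of $T_pX$. Otherwise $\Inv Y\neq0$ by Lemma \ref{lem: slices}. The core $Y'$ is then a contractible homology manifold of dimension $k\leq3$.

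Triangulated homology manifolds of dimension at most $3$ are PL manifolds. By definable triviality at infinity, $Y'$ is therefore definably homeomorphic to the interior of a compact contractible PL $k$-manifold. This manifold is a ball; for $k=3$ we use Perelman's solution of the Poincar\'e conjecture \cite{MT}. So $Y'$ is definably homeomorphic to $\R^k$, and c) of Theorem \ref{trm: main} holds.

The resulting polyhedron is a topological manifold of dimension at most $4$. Its vertex links are manifolds of dimension at most $3$ with the homotopy type of a sphere. Hence they are PL spheres, and the polyhedron is a PL manifold.
\end{proof}

\end{document}
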